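\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}

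\begin{document}

\title[The magnetic response of a disordered metal]{Landau diamagnetism and the de Haas--van Alphen effect in a disordered metal, down to zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a three-dimensional gas of independent fermions in a uniform magnetic field $b$ and a Gaussian random potential with analytic covariance and small strength $\lambda$. We prove that the bulk magnetization and orbital susceptibility exist at zero temperature. We then compute them, uniformly in the temperature, for all fields up to and somewhat beyond the collision rate $1/\tau\asymp\lambda^2$. Below this rate the susceptibility equals Landau's value up to $O(\lambda^2)$, even though the Landau levels are broadened by much more than their spacing and the temperature. At fields of the order of $1/\tau$, both quantities are given by the Lifshitz--Kosevich formula with Dingle's damping factor $e^{-\pi k/(b\tau)}$, where $\tau$ is the golden rule lifetime.
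\end{abstract}

\subjclass[2020]{82B44, 82B10, 81Q10, 82D35}
\keywords{Random Schr\"odinger operators, diamagnetism, de Haas--van Alphen effect, Dingle factor, complex dilation}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
This paper determines the orbital magnetic response of a weakly disordered metal at low temperature. For the clean electron gas the response has two parts: the steady diamagnetism of Landau \cite{La}, and the de Haas--van Alphen oscillations, which are described by the Lifshitz--Kosevich formula \cite{LK}. Both are computed from sharp Landau levels. Impurities broaden these levels by the collision rate $1/\tau$, and in a weak field the broadening exceeds the level spacing $b$. It is an old question what then remains of the two effects. Peierls \cite{Pe} argued that Landau's value survives when $1/\tau$ is small compared with the temperature $T$. Dingle \cite{Di} postulated a Lorentzian broadening, which leads to two predictions for all temperatures, including $T=0$:
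\begin{itemize}
\item[(a)] the steady susceptibility keeps Landau's value as long as $1/\tau$ is small compared with the Fermi energy;
\item[(b)] the $k$-th harmonic of the oscillations is multiplied by $e^{-\pi k/(b\tau)}$.
\end{itemize}
These predictions are supported by formal perturbation theory, and (b) is the standard way to measure $\tau$, see \cite{Sh}.

On the rigorous side, Landau diamagnetism of the perfect gas was studied in \cite{ABN}. For periodic potentials, Helffer and Sj\"ostrand \cite{HS} treated the de Haas--van Alphen effect, and Briet, Cornean and Savoie \cite{BCS} obtained the zero-temperature susceptibility and the Landau--Peierls formula. Briet and Savoie \cite{BS} took up the disordered case. They proved the thermodynamic limit of the magnetization and of the zero-field susceptibility at fixed $T>0$. Their limits are contour integrals whose bounds blow up as $T\to0$, and the values of these integrals are left undetermined. Later results include formulas for the zero-temperature magnetization under a localization hypothesis \cite{ST}, and expansions of the density of states for two-dimensional lattice models whose disorder is so weak that the Landau bands stay separated \cite{BH}. To our knowledge, neither (a) nor (b) has been proved for a three-dimensional continuum random Schr\"odinger operator.

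We prove both for a class of Gaussian potentials. There are two difficulties. First, at $T=0$ one needs the averaged resolvent and its $b$-derivatives on the real axis. Weak-coupling methods such as \cite{ESY,BDH}, developed without magnetic field, stop at a distance $\lambda^{2+c}$ from the axis. Second, the oscillating part of the pressure has size $b^{5/2}\asymp\lambda^5$. It is therefore smaller than the corrections of order $\lambda^2$ and $\lambda^4$ to the steady part.

\subsection{The setting and the main results}
We use units in which $\hbar$, the mass, $k_B$ and $q/c$ equal one, and we ignore spin. Let $p=-i\nabla$ and $\ba(x)=\frac12(-x_2,x_1,0)$. On $L^2(\R^3)$ consider
\[
H=H_0+\lambda V,\qquad H_0=\tfrac12(p-b\ba)^2=H_\perp+\tfrac12p_3^2 .
\]
We make two assumptions.
\begin{itemize}
\item[(G)] $V=u*\xi$, where $\xi$ is the real Gaussian white noise on $\R^3$ and $\int u=1$.
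\item[(A)] $u(x)=v(x_1^2+x_2^2+x_3^2)$, where $v$ is holomorphic in a sector $\{|\arg(s+s_0)|<\alpha\}$ with $s_0,\alpha>0$, is real for real $s$, and decays faster than any power of $|s|$ in the sector.
\end{itemize}
Thus $V$ is a smooth, centered, stationary Gaussian field with covariance $\mathcal C=u*u$. Almost surely $H$ is essentially self-adjoint on $C_c^\infty(\R^3)$. Let $\Delta$ be the unit cube centered at $0$ and put $\cT(A)=\E\Tr(\one_\Delta A\one_\Delta)$. The density of states measure $\cN$ is defined by $\int f\,\dd\cN=\cT f(H)$. It is the almost sure limit of the finite-volume eigenvalue counting measures per unit volume \cite{HLMW}.

The bulk pressure at temperature $T\ge0$ and chemical potential $\mu$ is
\begin{equation}\label{P}
P(T,\mu,b)=\int f_T(\mu-E)\,\cN(\dd E),\qquad f_T(x)=T\ln(1+e^{x/T}),\quad f_0(x)=\max(x,0).
\end{equation}
The magnetization and the orbital susceptibility are $\cX_1=\partial_bP$ and $\cX_2=\partial_b^2P$. Landau's value is
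\begin{equation}\label{Lan}
\cX_{\rm Lan}(T,\mu)=-\frac1{12}\int_0^\infty f_T''(\mu-E)\frac{\sqrt{2E}}{2\pi^2}\,\dd E,\qquad \cX_{\rm Lan}(0,\mu)=-\frac{\sqrt{2\mu}}{24\pi^2}.
\end{equation}
Throughout, $I\subset(0,\infty)$ is a compact interval. Our first result is prediction (a).

\begin{theorem}\label{T1}
Suppose (G) and (A), and let $\kappa>0$. There are $\lambda_0,C>0$ such that the following holds for $0<\lambda\le\lambda_0$ and $0\le T\le1$.\\
i) $P(T,\cdot,\cdot)$ is a $C^\infty$ function on $I\times[-\lambda,\lambda]$, and its derivatives are continuous in $T\in[0,1]$.\\
ii) For $\mu\in I$ and $|b|\le\lambda^{2+\kappa}$,
\[
|\cX_2(T,\mu,b)-\cX_{\rm Lan}(T,\mu)|\le C\lambda^2,\qquad |\cX_1(T,\mu,b)-b\,\cX_{\rm Lan}(T,\mu)|\le C\lambda^2|b| .
\]
iii) The map $\lambda\mapsto\cX_2(T,\mu,0)$ extends to an even $C^\infty$ function on $[-\lambda_0,\lambda_0]$, with derivatives bounded uniformly in $T\in[0,1]$ and $\mu\in I$. In particular it has a complete asymptotic expansion in powers of $\lambda^2$.
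\end{theorem}

For prediction (b) we need the Born self-energy. With $\hat u(q)=\int e^{-iq\cdot x}u(x)\,\dd x$ and any $q_0\in\R^3$ such that $|q_0|=\sqrt{2E}$, set
\begin{equation}\label{sigma}
\sigma(E)=\int\frac{\dd q}{(2\pi)^3}\frac{\hat u(q_0-q)^2}{\frac12q^2-E-i0}=\frac2{|q_0|}\int_0^\infty\mathcal C(r)e^{i|q_0|r}\sin(|q_0|r)\,\dd r .
\end{equation}
The function $\sigma$ is smooth on $(0,\infty)$, and $\Im\sigma>0$ because $\hat u(0)=1$. The golden rule collision rate, the shifted Fermi energy and the thermal factor are
\[
\frac1\tau=2\lambda^2\Im\sigma(\mu),\qquad \mu_*=\mu+\lambda^2\Re\sigma(\mu),\qquad \cR_T(t)=\frac{\pi Tt}{\sinh(\pi Tt)},\quad\cR_0=1 .
\]

\begin{theorem}\label{T2}
Suppose (G) and (A). There is an absolute constant $\kappa>0$ such that, as $\lambda\to0$,
\begin{align*}
\cX_1(T,\mu,b)&=-\frac{\mu\, b^{1/2}}{4\pi^3}\bigg\{\sum_{k=1}^\infty\frac{(-1)^k}{k^{3/2}}\,\cR_T\Big(\frac{2\pi k}b\Big)e^{-\frac{\pi k}{b\tau}}\sin\Big(\frac{2\pi k\mu_*}b-\frac\pi4\Big)+O(\lambda^\kappa)\bigg\},\\
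\cX_2(T,\mu,b)&=\frac{\mu^2}{2\pi^2b^{3/2}}\bigg\{\sum_{k=1}^\infty\frac{(-1)^k}{k^{1/2}}\,\cR_T\Big(\frac{2\pi k}b\Big)e^{-\frac{\pi k}{b\tau}}\cos\Big(\frac{2\pi k\mu_*}b-\frac\pi4\Big)+O(\lambda^\kappa)\bigg\},
\end{align*}
uniformly in $0\le T\le1$, $\mu\in I$ and $\lambda^{2+\kappa}\le b\le\lambda^{2-\kappa}$.
\end{theorem}

\begin{remark}
$i)$ Theorem \ref{T1} $i)$ is false for $\lambda=0$. At $T=0$ the clean susceptibility is unbounded near each of the fields $b=\mu/(n+\frac12)$, and these accumulate at $0$.

$ii)$ Together the theorems cover all fields $0\le b\le\lambda^{2-\kappa}$. Theorem \ref{T2} includes every fixed value of $b\tau\in(0,\infty)$. It shows that the threshold $\lambda^{2+\kappa}$ in Theorem \ref{T1} $ii)$ cannot be replaced by $c\lambda^2$ for any $c>0$.

$iii)$ The proof of Theorem \ref{T1} $iii)$ also applies to the density $\varrho=\partial_\mu P(0,\mu,0)$. Hence $\cX_2(0,\mu,0)=-(6\pi^2\varrho)^{1/3}/(24\pi^2)+O(\lambda^2)$, a disordered counterpart of the formula in \cite{BCS}.
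\end{remark}

\subsection{Discussions and examples}
The normalization $\int u=1$ only means $\int u\ne0$, since $\lambda$ can be rescaled. Up to normalization, (A) holds for $u(x)=e^{-|x|^2}$ and for the softened screened Coulomb potential $u(x)=\la x\ra^{-1}e^{-\la x\ra}$, where $\la x\ra=(1+|x|^2)^{1/2}$. Gaussian fields are the high-density limits of centered Poisson potentials. They are unbounded below and so lie outside the class of \cite{BS}. Conversely, our proof uses the Gaussian structure and does not cover the Poisson and alloy potentials of that paper. We start from the bulk pressure \eqref{P}, so the infinite-volume limit is taken before the derivatives in $b$ and before $T\to0$. We assume nothing about the spectral type of $H$.

The proof uses complex dilation \cite{AC} and positive commutators \cite{Mo}. A single realization of $V$ cannot be dilated, because $x\cdot\nabla V$ grows at infinity. Its law can be dilated, because this only changes $u$. Dilations on the probability space of a Gaussian potential were used by Duerinckx and Shirley \cite{DS}, without magnetic field and on the kinetic time scale. A magnetic field allows a global dilation only along $x_3$, and this does not damp the cyclotron orbits with $p_3=0$. We show that the disorder supplies the missing positivity by scattering these orbits to $p_3\ne0$. Positivity that comes from the golden rule is familiar from \cite{BFSS}. The use of random matrix norm estimates to reach the scale $\lambda^2$ follows Black, Drogin and Hern\'andez, see \cite{BDH} and the references there.

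The positivity fails in rare regions. There we move the white noise into the complex domain, by an amount that depends on the configuration, inside a random walk expansion. Random walk expansions with a fixed complex contour are classical at strong disorder \cite{CFS}.

\subsection{The content}
In Section 2 we reduce the problem to estimates on a localized Fourier transform $\cK(t)$ of $\cN$. In Section 3 we introduce the dilations and show that $\cK(t)$ is negligible before the first cyclotron period. Section 4 contains the positivity estimate. In Section 5 we deduce that $\cK(t)$ is negligible beyond the collision time. In Section 6 we compute the oscillating part of the density of states. Theorems \ref{T1} and \ref{T2} are proved in Section 7, and two technical lemmas in the Appendix.

\section{Regularity of the smoothed traces in the $b$-parameter}

Constants $C,c>0$ may depend on $u$, on $I$, on the fixed exponents $\kappa,\eps$ and on orders such as $n,k,N$. They never depend on $\lambda,b,T,\mu,t$ or the energy. A constant $C$ in an exponent is absolute. We write $O(s^\infty)$ for a quantity that is $O(s^N)$ for every $N$. We denote Schatten norms by $\|\cdot\|_{\fI_q}$, and we set $\Lambda_R=(-R,R)^3$ and $\la A\ra=\la\psi,A\psi\ra$. We fix an even function $\zeta\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$.

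The measure $\cN$ is even in $b$, by complex conjugation, and even in $\lambda$. The Feynman--Kac--It\^o formula and Jensen's inequality give $\int e^{-sE}\cN(\dd E)\le(2\pi s)^{-3/2}e^{s^2\lambda^2\mathcal C(0)/2}$, see \cite{BLM}. Hence, for $|\lambda|\le1$,
\begin{equation}\label{tail}
\cN((-\infty,E])\le C\min(e^{E},\la E\ra^{3/2}).
\end{equation}
On a cube of side $L$, the supremum of $|V|$ has $L^q(\mathbb P)$ norm at most $C_q\ln(2+L)$. We also use the Landau--Kolmogorov inequality. If $h$ is smooth on an interval or a rectangle with sides at least $l$, then
\begin{equation}\label{interp}
\|D^nh\|_\infty\le C\big(l^{-n}\|h\|_\infty+\|h\|_\infty^{1-n/N}\|D^Nh\|_\infty^{n/N}\big),\qquad n\le N .
\end{equation}

Call an operator $\mathsf H=\frac12\sum_ic_i(p_i-A_i)^2+U$ \emph{admissible} if $c_i\in[\frac12,2]$, $A$ is smooth and real, $|U|\le{\rm const}\cdot\la x\ra$, and $\Im U$ is bounded and nonpositive. The following form of the Combes--Thomas estimate is proved in the Appendix.

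\begin{lemma}\label{local}
Let $\mathsf H,\mathsf H'$ be admissible, with the same coefficients on $\Lambda_{2R}$, $R\ge1$. Let $G,G'$ be their resolvents at $z$, where $\eta=\Im z\in(0,1]$, and let $\nu\ge\la z\ra+\sup_{\Lambda_{2R}}|U|$. For every bounded $g$ supported in $\Lambda_R$ and every $N$,
\[
\|Gg\|_{\fI_2}\le C\frac\nu\eta\|g\|_2,\qquad\|(G-G')g\|_{\fI_2}\le C\frac\nu\eta\Big(\frac\nu{R\eta}\Big)^N\|g\|_2 .
\]
The same bounds hold with $g$ on the left. For self-adjoint operators they also hold when $\Im z=-\eta$.
\end{lemma}

\begin{proposition}\label{apriori}
Let $f\in C_c^\infty((E_*-1,E_*+1))$. Then $\cT f(H)$ is a smooth function of $(b,\lambda)\in[-1,1]^2$, and its derivatives of order $n$ are bounded by $C\la E_*\ra^{2n+4}\|f\|_{C^{2n+4}}$.
\end{proposition}

\begin{proof}
Let $\eta=|\Im z|\in(0,1]$ and $h(b,\lambda)=\cT\big((H-z)^{-1}(H-i)^{-1}\big)$. Let $\chi_R=\zeta(|x|/4R)$, so that $\chi_R\ba$ is divergence free. Define $h_R$ like $h$, with $H$ replaced by
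\[
H^R=\tfrac12(p-b\chi_R\ba)^2+\lambda\one_{\Lambda_{2R}}V .
\]
Put $\nu=2\la z\ra+\sup_{\Lambda_{2R}}|V|$. We have $\|(p-b\chi_R\ba)(H^R-z)^{-1}\|\le C\nu/\eta$, so each derivative in $(b,\lambda)$ costs at most a factor $CR\nu/\eta$. With Lemma \ref{local} this gives
\[
\|h_R\|_{C^n}\le C\,\E\big[(\nu/\eta)^2(R\nu/\eta)^n\big],\qquad|h-h_R|\le C\,\E\big[(\nu/\eta)^2(\nu/R\eta)^N\big].
\]
Let $R_0=(\la z\ra/\eta)^{1+\eps}$. For $R\ge R_0$ the second bound is $O(R^{-\infty})$, and the first is at most a power of $R$. By \eqref{interp}, $\|h_{2R}-h_R\|_{C^n}\le C/R$. We sum over $R=2^jR_0$ and choose $\eps=1/(2n+2)$. This gives $\|h\|_{C^n}\le C(\la z\ra/\eta)^{2n+3}$. It remains to apply the Helffer--Sj\"ostrand formula to the function $(E-i)f(E)$.
\end{proof}

Fix a compact interval $J\subset(0,\infty)$ and a real smooth function $\Theta$ that is supported in the interior of $J$ and equals $1$ near $I$. Define
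\[
\cK(t)=\int\Theta(E)e^{-itE}\,\cN(\dd E).
\]
By Proposition \ref{apriori},
\begin{equation}\label{Kder}
|D^n_{b,\lambda}\cK(t)|\le C\la t\ra^{2n+4},\qquad|b|,|\lambda|\le1 .
\end{equation}

\begin{corollary}\label{split}
Let $a_T(t)=-(1-\zeta(t))\,t^{-2}\cR_T(t)$. Then
\begin{equation}\label{Psplit}
P(T,\mu,b)=P_{\rm reg}+\frac1{2\pi}\int a_T(t)e^{it\mu}\cK(t)\,\dd t,
\end{equation}
where $P_{\rm reg}$ is smooth in $(\mu,b,\lambda)\in I\times[-1,1]^2$. Its derivatives are continuous in $T\in[0,1]$ and uniformly bounded. Both terms in \eqref{Psplit} are even in $b$ and in $\lambda$.
\end{corollary}

\begin{proof}
Let $g_T(x)=\frac1{2\pi}\int a_T(t)e^{itx}\dd t$. The Fourier transform of $f_T''$ is $\cR_T$, so that of $(f_T-g_T)''$ is $\zeta\cR_T$. Hence $\tilde f(E)=f_T(\mu-E)-\Theta(E)g_T(\mu-E)$ is smooth in $(\mu,E)$. Its derivatives are continuous in $T$ and bounded by $C\min(\la E\ra,e^{-E})$. We have $P_{\rm reg}=\cT\tilde f(H)$. Split $\tilde f$ by a partition of unity into pieces supported in $(j-1,j+1)$, $j\in\Z$. By \eqref{tail} the $j$-th piece contributes $O(e^{-|j|/2})$. By Proposition \ref{apriori} and \eqref{interp}, the derivatives of this contribution are also exponentially small in $|j|$.
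\end{proof}

\section{Dilation of the law of the potential}

\subsection{Two analytic families}
For $\Im z>0$ let $m(z)=\cT(H-z)^{-2}$. Then $\pi^{-1}\Im m(\cdot+i0)$ is the distributional derivative of $\cN$. Set
\[
u_\theta(x)=e^{\theta/2}v(x_1^2+x_2^2+e^{2\theta}x_3^2),\qquad\tilde u_\theta(x)=e^{3\theta/2}v(e^{2\theta}|x|^2).
\]
By (A) there is a small $\theta_0>0$ such that both are holomorphic in $|\theta|<4\theta_0$, with values in the Schwartz space. Put $V_\theta=u_\theta*\xi$ and $\tilde V_\theta=\tilde u_\theta*\xi$. These fields are real for real $\theta$. The logarithmic bound on $\sup|V|$ also holds for their suprema over a cube and over $|\theta|\le2\theta_0$. Define
\begin{gather*}
H_\theta=H_{0,\theta}+\lambda V_\theta,\qquad H_{0,\theta}=H_\perp+\tfrac12e^{-2\theta}p_3^2,\\
\tilde H_\theta=\tfrac12(e^{-\theta}p-e^\theta b\ba)^2+\lambda\tilde V_\theta .
\end{gather*}
Let $\theta$ be real. The fields $V_\theta(x)$ and $V(x_1,x_2,e^\theta x_3)$ have the same covariance. So $H_\theta$ has the same law as the conjugate of $H$ by the unitary dilation in $x_3$. Likewise $\tilde H_\theta$ corresponds to the isotropic dilation. By stationarity, for real bounded $g$ with compact support,
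\begin{equation}\label{law}
\|g\|_2^2\,m(z)=e^{-\theta}\,\E\Tr\big(g(H_\theta-z)^{-2}g\big)=e^{-3\theta}\,\E\Tr\big(g(\tilde H_\theta-z)^{-2}g\big).
\end{equation}

From now on $\vartheta=\Im\theta$ and $\mathbb D^+_r=\{|\theta|\le r,\ \vartheta\ge0\}$. We use the two-constants theorem in the following form. If $h$ is continuous on $\mathbb D_r^+$ and holomorphic in its interior, then
\begin{equation}\label{twoc}
|h(ir/2)|\le\Big(\sup_{[-r,r]}|h|\Big)^{1/3}\Big(\sup_{\mathbb D^+_r}|h|\Big)^{2/3}.
\end{equation}

\subsection{Times shorter than the cyclotron period}

\begin{proposition}\label{short}
Let $\eps>0$. If $|t|\ge1$, $|b|\le|t|^{-1-\eps}$ and $|\lambda|\le|t|^{-1/3}$, then $|D^n_{b,\lambda}\cK(t)|\le C|t|^{-N}$ for all $n,N$.
\end{proposition}

\begin{proof}
By \eqref{interp} and \eqref{Kder} it suffices to treat $n=0$. We may assume that $\eta=1/|t|$ is small. Let $R=\eta^{-1-\eps/2}$, and cut off $\tilde H_\theta$ as in the proof of Proposition \ref{apriori}:
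\[
\tilde H^R_\theta=\tfrac12e^{-2\theta}p^2-b\chi_R\ba\cdot p+Y_\theta,\qquad Y_\theta=\tfrac12e^{2\theta}b^2\chi_R^2\ba^2+\lambda\one_{\Lambda_{2R}}\tilde V_\theta .
\]
The middle term is symmetric, and $|b|R\le\eta^{\eps/2}$. There is an event $\cG$ of probability $1-O(\eta^\infty)$ on which $\|Y_\theta\|_\infty=o(1)$ for all $|\theta|\le2\theta_0$. On $\cG$, Cauchy's estimate gives $\|\Im Y_\theta\|_\infty=o(1)\vartheta$ for $\theta\in\mathbb D^+_{\theta_0}$.

Let $\Re z$ lie in a small fixed neighborhood of $J$, and let $0\le\Im z\le1$ and $\|\psi\|=1$. If $\la p^2\ra\le\Re z$, then $\Re\la\tilde H^R_\theta-z\ra\le-c$. Otherwise $\Im\la\tilde H_\theta^R-z\ra\le-c\vartheta-\Im z$. The adjoint $\tilde H^R_{\bar\theta}$ has the same domain, so
\[
\|(\tilde H^R_\theta-z)^{-1}\|\le C/(\vartheta+\Im z).
\]
The same bound holds after multiplication by $1+p^2$ on either side. Therefore
\[
\tilde m(z,\theta)=e^{-3\theta}\,\E\big[\one_\cG\Tr\one_\Delta(\tilde H_\theta^R-z)^{-2}\one_\Delta\big]
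\]
is holomorphic and bounded by $C(\vartheta+\Im z)^{-2}$. By a Neumann series, $\tilde m(\cdot,i\theta_0/2)$ is holomorphic and bounded in a fixed complex neighborhood of $J$.

For real $\theta$ and $\Im z\ge\eta/2$, Lemma \ref{local} and \eqref{law} give $\tilde m(z,\theta)-m(z)=O(\eta^\infty)$. By \eqref{twoc} this remains true at $\theta=i\theta_0/2$. Cauchy's estimate now yields
\begin{equation}\label{mshort}
|m^{(k)}(E+i\eta)|\le C\qquad\text{for }E\in J\text{ and every }k .
\end{equation}

Let $\phi\in C_c^\infty(J)$, and let $\tilde\phi$ be an almost analytic extension supported over $J$. Since $|m(z)|\le C(\Im z)^{-2}$ and $|t|\eta=1$, Stokes' formula gives
\[
\int\phi(E)e^{\pm itE}m(E+i0)\,\dd E=\int_{\R+i\eta}\tilde\phi(z)e^{\pm itz}m(z)\,\dd z+O(\eta^\infty).
\]
The right side is $O(\eta^\infty)$, by \eqref{mshort} and integration by parts. Thus $\int(\phi e^{-itE})'\,\cN(\dd E)=O(\eta^\infty)$. The bounded quantities $\cK_j=\int\Theta^{(j)}e^{-itE}\cN(\dd E)$ therefore satisfy $it\cK_j=\cK_{j+1}+O(\eta^\infty)$. Iterating this gives $\cK_0=O(\eta^\infty)$.
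\end{proof}

\section{A positivity estimate created by the disorder}

In Sections 4 to 6 we assume that $\lambda>0$ is small, $|b|\le\lambda$ and $E\in J$. The side of every cube $\Lambda$ is at most a fixed power of $1/\lambda$, and its center is arbitrary. We write $X\prec Y$ if $\|X\|_{L^q(\mathbb P)}\le C_{q,\eps'}\lambda^{-\eps'}Y$ for all $q<\infty$ and $\eps'>0$. Then $X\le\lambda^{-\eps'}Y$ holds \emph{with overwhelming probability} (w.o.p.), that is, with probability $1-O(\lambda^\infty)$.

\subsection{Preliminaries}
We identify a function $F$ on $[0,\infty)\times\R$ with the operator $F(H_\perp,p_3)$, and also with the function $F(\frac12(q_1^2+q_2^2),q_3)$ of $q\in\R^3$. With $E_n=|b|(n+\frac12)$,
\begin{equation}\label{TF}
\cT(F)=\frac{|b|}{4\pi^2}\sum_{n\ge0}\int F(E_n,q_3)\,\dd q_3 .
\end{equation}
For $b=0$ the Riemann sum becomes an integral. It follows that, for $0<s\le1$,
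\begin{equation}\label{vol}
\cT\one_{\{|H_0-E|\le s\}}\le C(s+|b|s^{1/2}),\qquad\cT\one_{\{|H_0-E|+p_3^2\le s\}}\le C(s+|b|)s^{1/2}.
\end{equation}
Put $[F]=(\cT|F|^2)^{1/2}$ and $\Pi=\one_{\{|H_0-E|\le\lambda\}}$. For a Schwartz function $F$ define
\[
F^\sharp_\theta(q_0)=\int\frac{\dd q}{(2\pi)^3}\,\hat u_\theta(q_0-q)^2F(q),\qquad Y_{F,\theta}=\one_\Lambda\big(V_\theta FV_\theta-F_\theta^\sharp\big)\one_\Lambda .
\]
The function $F_\theta^\sharp$ is axially symmetric. By Whitney's theorem on even functions, it is again a Schwartz function of $(H_\perp,p_3)$, and it depends continuously on $F$. The next lemma is proved in the Appendix.

\begin{lemma}\label{conc}
There is a fixed Schwartz seminorm $|\cdot|_*$ such that the following holds uniformly in $|\theta|\le2\theta_0$.\\
i) If $A,B$ are bounded functions of $(H_\perp,p_3)$ supported in $\{H_0\le C\}$, then
\[
\|A\one_\Lambda V_\theta B\|\prec\|A\|\,[B]+[A]\,\|B\| .
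\]
ii) For Schwartz $F$, the kernel of $F_\theta^\sharp$ is bounded by $C|F|_*\la x-y\ra^{-4}$, and
\[
\|Y_{F,\theta}\|\prec|F|_*,\qquad\|\Pi Y_{F,\theta}\Pi\|\prec\lambda^{1/2}|F|_* .
\]
\end{lemma}

\subsection{The estimate}
We have $\Im\la H_\theta\ra=-\vartheta\la B_\theta\ra$, where
\[
B_\theta=c_\theta p_3^2-\lambda V'_\theta,\qquad c_\theta=e^{-2\Re\theta}\frac{\sin2\vartheta}{2\vartheta},\qquad V'_\theta=\frac{V_\theta-V_{\bar\theta}}{\theta-\bar\theta}.
\]
For real $\theta$ these quantities are defined by continuity. The operator $B_\theta$ plays the role of Mourre's commutator. Without disorder it has no positive lower bound near the energies $E_n$.

\begin{proposition}\label{mourre}
There is an absolute $\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$ and $\delta=\lambda^\eps$. W.o.p., for all $|\theta|\le\delta$ and all normalized $\psi\in C_c^\infty(\Lambda)$, with $r=\|(H_\theta-E)\psi\|$,
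\begin{align}
\la B_\theta\ra+r&\ge\lambda^2,\label{M1}\\
\big\la|H_0-E|+p_3^2\big\ra&\le C\big(\la B_\theta\ra+r+\lambda^2/\delta\big).\label{M2}
\end{align}
\end{proposition}

By density, both bounds extend to $H^2$ functions with compact support in $\Lambda$.

\begin{proof}
Let $\eta_0=\lambda^2\delta^{-1/2}$ and $D=|H_0-E|+\eta_0$. By \eqref{vol}, $\cT(D^{-1}\one_{\{D\le1\}})\le C\ln(1/\lambda)$. We use Lemma \ref{conc} $i)$ when both factors $D^{-1/2}$ are restricted to $\{D\le1\}$, and $\sup_\Lambda|V_\theta|\prec1$ for the other terms. This gives
\[
\lambda\|D^{-1/2}\one_\Lambda V_\theta D^{-1/2}\|\prec\lambda\eta_0^{-1/2}=\delta^{1/4}.
\]
Now apply Cauchy's formula on the circle $|\theta|=2\theta_0$. W.o.p., for all $|\theta|\le\delta$, the left side is at most $\frac14$, the same is true with $V'_\theta$ in place of $V_\theta$, and $\sup_\Lambda|V_\theta-V|\le\delta^{3/4}$.

Put $s=\la p_3^2\ra$. Pairing $(H_\theta-E)\psi$ with $\operatorname{sgn}(H_0-E)\psi$ gives
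\[
\la D\ra\le\eta_0+r+2\delta s+\tfrac14\la D\ra .
\]
Also $\la B_\theta\ra\ge\frac34s-\frac14\la D\ra$. Hence
\begin{equation}\label{M3}
\la D\ra\le\tfrac43(\eta_0+r+2\delta s),\qquad\la B_\theta\ra+r\ge\tfrac12(s+r)-\tfrac13\eta_0 .
\end{equation}
This proves \eqref{M2}.

Suppose that \eqref{M1} fails. Then $s+r\le3\eta_0$ and $\la D\ra\le C\eta_0$ by \eqref{M3}, so $\|(1-\Pi)\psi\|\le\lambda^{1/3}$. Let $\Phi=p_3\,\zeta((H_0-E)/\delta)$. On the support of $\Phi$ we have $|H_{0,\theta}-E|\le C\delta$ and $|p_3|\le C$. Applying $\Phi$ to $(H_\theta-E)\psi$, we find
\[
\lambda\|\Phi V_\theta\psi\|\le C(r+\delta s^{1/2})\le C\lambda\delta^{3/4}.
\]
Consequently
\begin{equation}\label{M4}
\|\Phi V\psi\|^2\le C\delta^{3/2}.
\end{equation}

On the other hand, let $F=\Phi^2$, so that $|F|_*\le C\delta^{-C}$ and $\|\Phi V\psi\|^2=\la F_0^\sharp\ra+\la Y_{F,0}\ra$. We have $F_0^\sharp\ge0$. Moreover $F_0^\sharp\ge c\delta$ on the support of $\Pi$. Indeed, $\hat u^2\ge\frac12$ on a fixed ball around $0$, and the integral of $q_3^2$ over a cap of fixed size on the Fermi sphere is bounded below. By Lemma \ref{conc} $ii)$, w.o.p.,
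\[
|\la Y_{F,0}\ra|\le\|\Pi Y_{F,0}\Pi\|+2\lambda^{1/3}\|Y_{F,0}\|\le\lambda^{1/4}\delta^{-C}.
\]
If $\eps_0$ is small, it follows that $\|\Phi V\psi\|^2\ge c\delta/2$. This contradicts \eqref{M4}.
\end{proof}

\section{The bulk density of states}

Fix $\eps\in(0,\eps_0]$, $\delta=\lambda^\eps$ and $E\in J$.

\subsection{A deterministic resolvent bound}
Let $\ell=\lambda^{-3}$ and $\square_j=\ell j+\Lambda_\ell$ for $j\in\Z^3$. Define the \emph{defect} $d_j$ as the smallest number $d\ge0$ such that
\[
\la B_\theta\ra+\|(H_\theta-E)\psi\|\ge\lambda^2-d\qquad\text{and}\qquad\lambda\sup_{\square_j}\big(|V_\theta|+|V_\theta'|\big)\le1+d
\]
for all $|\theta|\le\delta$ and all normalized $\psi\in C_c^\infty(\square_j)$. Put $e_j=(d_j-\lambda^2/4)_+$. By Proposition \ref{mourre}, $d_j=0$ w.o.p. Moreover $d_j\prec1$. Hence, uniformly in $j$,
\begin{equation}\label{dsmall}
\E\,d_j^2=O(\lambda^\infty).
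\end{equation}
Adding a real $h\in L^2$ to $\xi$ changes $d_j$ by at most $C\lambda\sup_{\square_j}(\la\cdot\ra^{-4}*|h|)$. This convolution varies by a bounded factor on unit balls, so its supremum is controlled by its $L^2(\square_j)$ norm. Therefore
\begin{equation}\label{dlip}
\sum_j|d_j(\xi+h)-d_j(\xi)|^2\le C\lambda^2\|h\|_2^2 .
\end{equation}

For $R\ge\lambda^{-6}$ and $y\in\R^3$ let $Q_y=y+\Lambda_{4R}$ and $W_y(x)=\min\{1,\operatorname{dist}(x,y+\Lambda_{2R})/R\}$. Given a bounded complex function $U$, define on the domain of $H_0$
\begin{equation}\label{Hy}
\cH_y=H_{0,\theta}+\one_{Q_y}(\lambda V_\theta-iU)-iW_y .
\end{equation}
The next lemma says that an absorbing potential $U$ compensates for the defects.

\begin{lemma}\label{det}
Let $0<\vartheta_1\le\delta$ and $\theta\in\mathbb D^+_{\vartheta_1}$. Suppose that on each $\square_j$ that meets $Q_y$,
\begin{equation}\label{Ucond}
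\inf_{\square_j}\Re U\ge4\vartheta_1e_j,\qquad\sup_{\square_j}|U|\le C_0\inf_{\square_j}\Re U .
\end{equation}
Let $\lambda$ be small, depending only on $C_0$, $\eps$ and $J$. If $|\Re z-E|\le\lambda^2/8$, $\Im z\ge0$ and $\gamma:=\vartheta\lambda^2+\Im z>0$, then $\cH_y-z$ is invertible, and
\[
\|(\cH_y-z)^{-1}\|\le\frac C\gamma,\qquad\|(1+H_0)^{1/2}(\cH_y-z)^{-1}\|\le\frac C\gamma+\frac C{\vartheta_1}.
\]
\end{lemma}

\begin{proof}
We drop the index $y$. Let $\|\psi\|=1$, $\varphi=(\cH-z)\psi$, $r=\|\varphi\|$ and $\eta=\Im z$. Choose real $\chi_j\in C_c^\infty(\square_j)$ that vary on the scale $\ell$ and satisfy $\sum\chi_j^2=1$. Set $\psi_j=\chi_j\psi$ and
\[
\tilde B=c_\theta p_3^2-\lambda\one_QV_\theta',\qquad w=\la W+\one_Q\Re U\ra,\qquad\bar e=\sum_je_j\|\one_Q\psi_j\|^2 .
\]
By \eqref{Ucond}, $4\vartheta_1\bar e\le w$. The imaginary and real parts of $\la\psi,\varphi\ra$ give
\begin{equation}\label{imre}
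\vartheta\la\tilde B\ra+w+\eta\le r,\qquad\la1+H_0\ra\le C(1+r+\bar e+w).
\end{equation}

If $\square_j\subset Q$, the definition of $d_j$ gives
\[
\la\psi_j,\tilde B\psi_j\ra\ge(\tfrac34\lambda^2-e_j)\|\psi_j\|^2-\|\psi_j\|\,\|(H_\theta-E)\psi_j\| .
\]
Here $(H_\theta-E)\psi_j=\chi_j\varphi+[H_{0,\theta},\chi_j]\psi+(z-E+iW+iU)\psi_j$, and
\[
\sup_{\square_j}(W+|U|)\le C\inf_{\square_j}(W+\Re U)+C\ell/R .
\]
If $\square_j\not\subset Q$, then $W=1$ on $\square_j$, and
\[
\la\psi_j,\tilde B\psi_j\ra\ge-(1+d_j)\|\one_Q\psi_j\|^2\ge\tfrac34\lambda^2\|\psi_j\|^2-e_j\|\one_Q\psi_j\|^2-2\la\psi_j,W\psi_j\ra .
\]
We sum over $j$. We use the Cauchy--Schwarz inequality, the bound $\sum_j\|[H_{0,\theta},\chi_j]\psi\|^2\le C\ell^{-2}\la1+H_0\ra$, and the identity $\sum_j\|p_3\psi_j\|^2=\|p_3\psi\|^2+O(\ell^{-2})$. With the second part of \eqref{imre} we obtain
\begin{align*}
\la\tilde B\ra&\ge\tfrac58\lambda^2-\bar e-r-\eta-Cw-C\lambda^3\la1+H_0\ra\\
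&\ge\tfrac12\lambda^2-2\bar e-2r-\eta-Cw .
\end{align*}
Insert this in the first part of \eqref{imre}. Since $2\vartheta\bar e\le w/2$ and $\vartheta$ is small, we get $\gamma+w\le Cr$. Then
\[
\la1+H_0\ra\le C(1+r/\vartheta_1)\le Cr^2(\gamma^{-1}+\vartheta_1^{-1})^2 .
\]
The lower bound on $r$ holds uniformly along the half-line $z+i[0,\infty)$. Far up this half-line $\cH-z$ is invertible, so it is invertible on all of it.
\end{proof}

\subsection{Continuation to the real axis}

\begin{proposition}\label{anal}
The function $m$ extends holomorphically to $\{\operatorname{dist}(z,J)<c\lambda^{11}\}$, and $|m|\le\lambda^{-C}$ there.
\end{proposition}

\begin{proof}
It suffices to work near the fixed energy $E$. Take $\vartheta_1=\lambda^9$ and $R=\lambda^{-12}$. In Steps 1 to 3, $\theta\in[-\vartheta_1,\vartheta_1]$ is real, $|\Re z-E|\le\lambda^2/8$ and $\lambda^{11}\le\Im z\le1$.

\emph{Step 1: a random walk expansion.} For $y\in R\Z^3$ let $\one_y$ be the indicator of $y+\Lambda_{R/2}$. Let $\tilde\chi_y$ be a cutoff on the scale $R$ that equals $1$ on this cube and is supported in $y+\Lambda_R$. Put $G=(H_\theta-z)^{-1}$, $G_y=(\cH_y-z)^{-1}$ with $U=0$, and $K_y=[H_{0,\theta},\tilde\chi_y]G_y$. Then $G\one_y=\tilde\chi_yG_y\one_y-GK_y\one_y$. Iterating, we get
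\begin{equation}\label{walk}
\one_\Delta G\one_\Delta=\sum_{n<N}(-1)^n\sum_{|\mathbf y|=n}\one_\Delta\tilde\chi_{y_n}G_{y_n}X_{\mathbf y}+(-1)^N\sum_{|\mathbf y|=N}\one_\Delta GX_{\mathbf y},
\end{equation}
where $X_{\mathbf y}=\one_{y_n}K_{y_{n-1}}\one_{y_{n-1}}\cdots\one_{y_1}K_{y_0}\one_\Delta$. The inner sums run over the $27^n$ paths $\mathbf y=(y_0,\dots,y_n)$ with $y_0=0$ and $|y_{k+1}-y_k|_\infty\le R$.

\emph{Step 2: a complex shift for each path.} Fix $\mathbf y$. Let $S$ be the set of $j$ such that $\square_j$ meets some $Q_{y_k}$, so that $|S|\le C(n+1)R^3$. With a large absolute constant $C_1$, define
\[
h=C_1\vartheta_1\lambda^{-1}\sum_{j\in S}e_j\phi_j,\qquad\phi_j(x)=\la x/\ell-j\ra^{-4},\qquad U=\lambda\,u_\theta*h .
\]
The function $h$ depends on $\xi$, but not on $\theta$ or $z$. We have $|\phi_j(x-x')/\phi_j(x)-1|\le C\la x'\ra^5/\ell$ and $\int u_\theta=e^{-\theta/2}$. Hence $u_\theta*\phi_j=(1+o(1))\phi_j$ pointwise, for all complex $|\theta|\le\vartheta_1$. So $U$ satisfies \eqref{Ucond} for each $Q_{y_k}$, with an absolute $C_0$. For real $\theta$ we have $U\ge0$.

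Let $\mathcal V\subset L^2$ be the real span of $\{\phi_j\}_{j\in S}$. Write $\xi=\mathsf x+\xi^\perp$, where $\mathsf x$ is a standard Gaussian vector in $\mathcal V$, independent of $\xi^\perp$. We condition on $\xi^\perp$. Since $\|\sum c_j\phi_j\|_2^2\le C\ell^3\sum c_j^2$, the bound \eqref{dlip} shows that $h:\mathcal V\to\mathcal V$ is Lipschitz with constant $C\vartheta_1\ell^{3/2}=C\lambda^{9/2}$.

Let $\Psi$ be a term of \eqref{walk} that belongs to the path $\mathbf y$, viewed as a function of $\mathsf x$. Consider
\[
\mathcal I(s)=\int_{\mathcal V}\Psi(\mathsf x-sh)\,e^{-(\mathsf x-sh)\cdot(\mathsf x-sh)/2}\det(1-s\,Dh)\,\dd\mathsf x,\qquad s\in\mathbb D_2^+ .
\]
Here $\Psi(\mathsf x-sh)$ is obtained by replacing $\lambda V_\theta$ with $\lambda V_\theta-sU$, whose imaginary part is nonpositive. So all the resolvents exist, and $\Psi(\mathsf x-sh)$ is holomorphic in $s$ and polynomially bounded in $\mathsf x$. The small Lipschitz constant of $h$ makes the integral converge uniformly. For real $s$ the map $\mathsf x\mapsto\mathsf x-sh$ is a bi-Lipschitz change of variables, so $\mathcal I(s)=\mathcal I(0)$. Hence $\mathcal I(i)=\mathcal I(0)$. We average over $\xi^\perp$; the integrability needed for this is shown in Step 3. The result is
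\begin{equation}\label{shift}
\E\,\Psi=\E\big[\mathcal J\,\Psi(\mathsf x-ih)\big],\qquad\mathcal J=\det(1-iDh)\,e^{i\mathsf x\cdot h+\|h\|_2^2/2}.
\end{equation}

\emph{Step 3: the cost of the shift.} Let $|d|^2=\sum_{j\in S}d_j^2$. The gradient of $e_j$ vanishes almost everywhere on $\{d_j\le\lambda^2/4\}$. So the rank of $Dh$ is almost everywhere at most $16\lambda^{-4}|d|^2$, and
\[
|\det(1-iDh)|\le\exp\big(C\lambda^{1/2}|d|^2\big).
\]
Also $\|h\|_2\le C\lambda^{7/2}|d|$. Thus $|\mathcal J|\le e^{|d|^2}$. By \eqref{dlip} and Gaussian concentration \cite[Sect. 4.5]{Bo}, $\mathbb P(|d|>\E|d|+s)\le2e^{-cs^2/\lambda^2}$. With \eqref{dsmall} we conclude that
\begin{equation}\label{cost}
\E\big[|\mathcal J|(1+|d|)^2\big]\le C\,\E e^{2|d|^2}\le Ce^{4\E|d|^2}\le Ce^{n+1}.
\end{equation}

After the shift, each $G_{y_k}$ is a resolvent of the kind treated in Lemma \ref{det}, with $\gamma\ge\lambda^{11}/2$. So, for every configuration,
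\begin{equation}\label{Ksmall}
\|G_{y_k}\|\le C\lambda^{-11},\qquad\|K_{y_k}\|\le CR^{-1}\lambda^{-11}=C\lambda .
\end{equation}
The shifted $G$ still has norm at most $1/\Im z$. By \eqref{shift} and \eqref{cost}, the expectation of the remainder in \eqref{walk} has norm at most $C\lambda^{-11}(C\lambda)^N$, which tends to zero.

We differentiate the resulting series in $z$. The derivative turns $G_{y_n}$ into $G_{y_n}^2$, or some $K_{y_k}$ into $K_{y_k}G_{y_k}$. Each term then contains a factor $\one_\Delta\tilde\chi_{y_n}G_{y_n}$ and a separate factor $G_{y_k}\one_{y_k}$. The potential in \eqref{Hy} is bounded by $C(1+|d|)$. So $(1+H_0)G_{y_k}$ and $G_{y_k}(1+H_0)$ have norms at most $C\lambda^{-11}(1+|d|)$, and both factors have Hilbert--Schmidt norm at most $\lambda^{-C}(1+|d|)$. By \eqref{law},
\begin{equation}\label{series}
m(z)=e^{-\theta}\sum_{n\ge0}(-1)^n\sum_{|\mathbf y|=n}\E\Big[\mathcal J\,\Tr\partial_z\big(\one_\Delta\tilde\chi_{y_n}G_{y_n}X_{\mathbf y}\big)(\mathsf x-ih)\Big],
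\end{equation}
where $h$ and $\mathcal J$ depend on $\mathbf y$. The sum over paths of length $n$ is bounded by $\lambda^{-C}(C\lambda)^n$.

\emph{Step 4: continuation.} By Lemma \ref{det}, these bounds on the terms of \eqref{series} hold for all $\theta\in\mathbb D^+_{\vartheta_1}$. The right side of \eqref{series} is thus holomorphic in $\theta$ and constant for real $\theta$. Hence \eqref{series} holds at $\theta=i\vartheta_1/2$. For this $\theta$ we have $\gamma\ge\lambda^{11}/2$ whenever $\Im z\ge0$. By a Neumann series, \eqref{Ksmall} persists for $\Im z\ge-c\lambda^{11}$. The series then defines the required extension.
\end{proof}

In particular $\cN$ has a smooth density $\rho$ on $J$, and $\rho'=\pi^{-1}\Im m$.

\subsection{Times longer than the collision time}
Proposition \ref{anal} reaches the real axis, but on a very small scale. We now recover the natural scale $\lambda^2$. Let $R=\lambda^{-2N}$, and let $\cG$ be the event that $d_j=0$ for all $\square_j$ that meet $Q_0$. It holds w.o.p. Let $\cH$ be the operator \eqref{Hy} with $y=0$ and $U=0$. On $\cG$, Lemma \ref{det} applies with $\vartheta_1=\delta$, and the potential of $\cH$ is bounded by $2$. So for $\theta=i\delta/2$ the resolvent $G=(\cH-E)^{-1}$ satisfies
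\begin{equation}\label{Gbound}
\|(1+H_0)G\|+\|G(1+H_0)\|\le C/(\delta\lambda^2)\qquad\text{on }\cG .
\end{equation}

\begin{proposition}\label{fv}
Let $k\ge0$, let $N$ be large enough depending on $k$, and let $\theta=i\delta/2$. For every real bounded $g\ne0$ supported in $\Lambda_R$,
\begin{equation}\label{fvf}
m^{(k)}(E)=(k+1)!\,e^{-\theta}\|g\|_2^{-2}\,\E\big[\one_\cG\Tr(gG^{k+2}g)\big]+O(1).
\end{equation}
In particular $|m^{(k)}(E)|\le C(\delta\lambda^2)^{-k-2}$.
\end{proposition}

\begin{proof}
Let $\eta=\lambda^N$. For $\theta\in\mathbb D_\delta^+$ put
\[
\tilde m(z,\theta)=e^{-\theta}\|g\|_2^{-2}\,\E\big[\one_\cG\Tr g(\cH-z)^{-2}g\big].
\]
Suppose $|z-E-2i\eta|\le\eta$. Then $|\tilde m|\le C\eta^{-2}$ by Lemma \ref{det}. For real $\theta$, Lemma \ref{local} and \eqref{law} give $\tilde m(z,\theta)-m(z)=O(\lambda^\infty)$. By \eqref{twoc} this also holds at $\theta=i\delta/2$. By Cauchy's estimate it holds for the $k$-th derivatives at $z=E+2i\eta$.

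Both $m$ and $\tilde m(\cdot,i\delta/2)$ are holomorphic and bounded by $\lambda^{-C}$ in the disc $|z-E|<c\lambda^{11}$, by Proposition \ref{anal} and \eqref{Gbound}. Moving $z$ from $E+2i\eta$ to $E$ therefore changes their $k$-th derivatives by at most $C\eta\lambda^{-C-11(k+1)}$. This is $O(1)$ for large $N$, which proves \eqref{fvf}. The last claim follows from \eqref{Gbound} and $\|(1+H_0)^{-1}g\|_{\fI_2}\le C\|g\|_2$.
\end{proof}

\begin{corollary}\label{long}
If $|b|\le\lambda$ and $|t|\ge\lambda^{-2-2\eps}$, then $|\partial_b^n\cK(t)|\le C|t|^{-N}$ for all $n,N$.
\end{corollary}

\begin{proof}
Integration by parts gives $|\cK(t)|\le C\lambda^{-(2+\eps)(k+1)}|t|^{-k}$ for every $k\ge1$. This proves the case $n=0$. The general case follows from \eqref{Kder} and \eqref{interp} on the interval $|b|\le\lambda$.
\end{proof}

The required smallness of $\lambda$ in this section depends on $\eps$, but not on $k$, $n$ or $N$.

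\section{The oscillating part of the density of states}

For $b>0$ let $t_k=2\pi k/b$ and
\begin{equation}\label{rosc}
\rho_{\rm osc}(E)=\frac1\pi\Re\sum_{k\ge1}(-1)^k(2\pi it_k)^{-1/2}e^{it_k(E+\lambda^2\sigma(E))}.
\end{equation}
When $b\asymp\lambda^2$, this function has size $\lambda$ and its fourth derivative has size $\lambda^{-7}$. Taking four derivatives thus makes the oscillations dominant.

\begin{proposition}\label{osc}
There is an absolute $c_1>0$ such that, for $0<b\le\lambda^{2-c_1}$,
\[
\sup_J|\rho^{(4)}-\rho_{\rm osc}^{(4)}|\le C\lambda^{-7+c_1}.
\]
\end{proposition}

\begin{proof}
We use two scales, $\delta_1=\lambda^{\eps_1}$ and $\delta=\lambda^\eps$. The exponent $\eps_1$ will be chosen first, and then $\eps=c_1$ much smaller. In this proof $X\lesssim Y$ means that $X\le C\delta^{-C}Y$ w.o.p. We use Proposition \ref{fv} with $k=3$, $\theta=i\delta/2$ and $g=\chi^5$, where $\chi=\zeta(2|x|/R)$. We take $R$ to be such a large power of $1/\lambda$ that every term below containing the factor
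\[
\|[H_{0,\theta},\chi](1+H_0)^{-1/2}\|\le C/R
\]
is negligible. Put $\sigma=\sigma(E)$ and
\[
M=(H_{0,\theta}-E-\lambda^2\sigma)^{-1},\qquad D=|H_0-E|+p_3^2+\lambda^2 .
\]
We have $-\Im M^{-1}=\frac12p_3^2\sin\delta+\lambda^2\Im\sigma$, and therefore $|M|\le C\delta^{-1}D^{-1}$. Since $b\le\lambda^2/\delta$, \eqref{vol} gives
\begin{equation}\label{TD}
\cT(D^{-2})\lesssim\lambda^{-1},\qquad\cT\big(D^{-1}\one_{\{D\le5\delta_1\}}\big)\lesssim\delta_1^{1/2}.
\end{equation}

\emph{Step 1: weighted bounds.} Let $\|\varphi\|=1$ and $\psi=\chi G^*\varphi$. Then $\|\psi\|\lesssim\lambda^{-2}$ and $\|(H_{\bar\theta}-E)\psi\|\le2$. Taking the imaginary part of $\la\psi,(H_{\bar\theta}-E)\psi\ra$ gives $|\la\psi,B_{\bar\theta}\psi\ra|\le4\delta^{-1}\|\psi\|$. By \eqref{M2}, $\la\psi,D\psi\ra\lesssim\lambda^{-2}$. In other words,
\begin{equation}\label{GD}
\|G\chi D^{1/2}\|\lesssim\lambda^{-1}.
\end{equation}
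Moreover $\|D^{-1/2}\chi\|_{\fI_4}^4=\|\chi D^{-1}\chi\|_{\fI_2}^2\le\|\chi\|_2^2\,\cT(D^{-2})$. Hence
\begin{equation}\label{I4}
\|G\chi^2\|_{\fI_4}^4+\|M\chi^2\|_{\fI_4}^4\lesssim R^3\lambda^{-5}.
\end{equation}

\emph{Step 2: the self-energy.} Define
\[
Z_1=\zeta\Big(\frac{H_0-E}{\delta_1}\Big)\zeta\Big(\frac{p_3^2}{\delta_1}\Big),\qquad Z_2=1-\zeta(\delta_1H_0),\qquad F=\frac{1-Z_1-Z_2}{H_{0,\theta}-E}.
\]
Then $F$ is smooth and compactly supported, and $|F|_*\lesssim\delta_1^{-C}$. Let $q_0=(\sqrt{2E},0,0)$ and $\Im z>0$. The integral
\[
\int\frac{\dd q}{(2\pi)^3}\frac{\hat u_\theta(q_0-q)^2}{\frac12(q_1^2+q_2^2+e^{-2\theta}q_3^2)-z}
\]
is independent of real $\theta$, as the substitution $q_3\to e^\theta q_3$ shows. So it has the same value at $\theta=i\delta/2$. There the denominator has modulus at least $c\delta(|\frac12q^2-E|+q_3^2)$ when $\Re z=E$, and the inverse of this bound is locally integrable. We may thus let $z\to E$, and the limit is $\sigma$ by \eqref{sigma}. The cutoffs $Z_1$ and $Z_2$ remove at most $C\delta^{-1}\delta_1^{1/2}$ from the integral. Since $F^\sharp_\theta$ is bounded and Lipschitz, we obtain
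\begin{equation}\label{self}
|F_\theta^\sharp-\sigma|\lesssim\delta_1^{1/2}+\delta_1^{-C}D^{1/2}.
\end{equation}

\emph{Step 3: $G$ is close to $M$.} Let $\mathsf v=\one_{Q_0}V_\theta$. A direct computation gives
\[
(H_{0,\theta}+\lambda\mathsf v-E)(1-\lambda F\mathsf v)M=1+\big\{\lambda(Z_1+Z_2)\mathsf v+\lambda^2(\sigma-\mathsf vF\mathsf v)\big\}M .
\]
Multiply on the left by $G\chi$ and use $W_0\chi=0$. By Lemma \ref{conc} $ii)$ with $\Lambda=Q_0$, we have $\chi\mathsf vF\mathsf v=\chi F^\sharp_\theta+\chi Y_{F,\theta}+O(|F|_*/R)$. Therefore, up to negligible terms,
\[
\chi M-G\chi=\lambda\chi F\mathsf vM+\lambda G\chi(Z_1+Z_2)\mathsf vM+\lambda^2G\chi(\sigma-F_\theta^\sharp)M-\lambda^2G\chi Y_{F,\theta}M .
\]
We estimate the four terms in operator norm.

The first term is $\lesssim\lambda^{-1}\delta_1^{-1}$. For the second, $\|D^{-1/2}Z_2\mathsf vM\|\lesssim\delta_1^{1/2}\lambda^{-2}$. We apply Lemma \ref{conc} $i)$ with $A=D^{-1/2}Z_1$ and $B=M\one_{\{D\le1\}}$, and we bound the part $M\one_{\{D>1\}}$ trivially. By \eqref{TD},
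\[
\|D^{-1/2}Z_1\mathsf vM\|\lesssim\lambda^{-3/2}+\delta_1^{1/4}\lambda^{-2}.
\]
By \eqref{GD}, the second term obeys this last bound too. The third term is $\lesssim\lambda^{-2}\delta_1^{1/2}+\lambda^{-1}\delta_1^{-C}$, by \eqref{Gbound} and \eqref{self}. In the fourth term we insert $1=\Pi+(1-\Pi)$ on both sides of $Y_{F,\theta}$. We have $\|G\chi(1-\Pi)\|\lesssim\lambda^{-3/2}$ and $\|(1-\Pi)M\|\lesssim\lambda^{-1}$. By Lemma \ref{conc} $ii)$, this term is $\lesssim\lambda^{-3/2}\delta_1^{-C}$.

Now fix $\eps_1$ so small that $\lambda^{1/2}\delta_1^{-C}\le\delta_1^{1/4}$. The commutator $[\chi,M]$ is negligible, so
\begin{equation}\label{GM}
\|(G-M)\chi^2\|\lesssim\lambda^{-2}\delta_1^{1/4}.
\end{equation}

\emph{Step 4: the trace.} The difference $\chi^5G^5\chi^5-(\chi G\chi)^5$ is a finite sum of products. Each product begins with $\chi^jG$, ends with $G\chi^{j'}$, where $j,j'\ge1$, and contains one commutator $[G,\chi]=-G[H_{0,\theta},\chi]G$. Its trace norm is therefore at most $\lambda^{-C}R^2$. The same holds with $M$ in place of $G$. By cyclicity, H\"older's inequality, \eqref{I4} and \eqref{GM},
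\[
|\Tr(gG^5g)-\Tr(gM^5g)|\lesssim R^3\lambda^{-7}\delta_1^{1/4}.
\]
By \eqref{Gbound}, the exceptional part of $\cG$ contributes $O(\lambda^\infty)$ to \eqref{fvf}. Let $m_0$ be the function $m$ for $\lambda=0$. Rotating the $q_3$ contour in \eqref{TF} gives $24e^{-\theta}\cT(M^5)=m_0'''(E+\lambda^2\sigma)$. We choose $\eps\le\eps_0$ so small that $\delta^{-C}\delta_1^{1/4}\le\delta$. Then
\begin{equation}\label{mm0}
m'''(E)=m_0'''\big(E+\lambda^2\sigma(E)\big)+O(\lambda^{-7+\eps}).
\end{equation}

\emph{Step 5: Poisson summation.} By \eqref{TF},
\[
m_0'''(z)=\frac b{2\pi}\sum_{n\ge0}\partial_z^4\big(2(E_n-z)\big)^{-1/2}=\frac{ib}{2\pi}\sum_{n\ge0}\int_0^\infty(2\pi it)^{-1/2}t^4e^{-it(E_n-z)}\,\dd t .
\]
For $\Re z$ near $J$, adding the terms with $n<0$ changes this by $O(1)$. Poisson's formula then gives
\[
m_0'''(z)=i\sum_{k\ge1}(-1)^k(2\pi it_k)^{-1/2}t_k^4e^{it_kz}+O(1).
\]
We insert this in \eqref{mm0} and use $\rho^{(4)}=\pi^{-1}\Im m'''$. The resulting sum differs from $\rho^{(4)}_{\rm osc}$ only by terms in which $\sigma$ is differentiated. These are bounded by $C\lambda^2\sum_kt_k^{7/2}e^{-c\lambda^2t_k}\le C\lambda^{-5}\delta^{-1}$.
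\end{proof}

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}

\subsection{Proof of Theorem \ref{T1}}
Choose $\eps\le\min(\eps_0,\frac12)$ such that $(2+2\eps)(1+\eps)\le2+\kappa$.

\subsubsection{Proof of $i)$}
By \eqref{Kder} and Corollary \ref{long}, we may differentiate \eqref{Psplit} under the integral sign, to any order in $(\mu,b)$. Continuity in $T$ follows by dominated convergence.

\subsubsection{Proof of $iii)$}
For $|\lambda|\le\lambda_0$ consider
\begin{equation}\label{X0}
\Big(\partial_b^2P_{\rm reg}+\frac1{2\pi}\int a_T(t)e^{it\mu}\partial_b^2\cK(t)\,\dd t\Big)\Big|_{b=0}.
\end{equation}
This expression is even in $\lambda$, and it equals $\cX_2(T,\mu,0)$ when $\lambda\ne0$. It suffices to show that $\partial_\lambda^l\partial_b^2\cK(t)|_{b=0}=O(|t|^{-\infty})$, uniformly in $0\le\lambda\le\lambda_0$. For $\lambda\le|t|^{-1/3}$ this is Proposition \ref{short}. On the rectangle $|b|\le|t|^{-1/3}\le\lambda\le\lambda_0$, Corollary \ref{long} gives $\cK(t)=O(|t|^{-\infty})$. By \eqref{interp} and \eqref{Kder}, the same holds there for all derivatives.

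\subsubsection{Proof of $ii)$}
Let $\lambda=0$ and $T>0$. Then $a_T$ decays exponentially, so \eqref{X0} is the zero-field susceptibility of the clean gas. The Euler--Maclaurin formula, applied to \eqref{TF}, shows that it equals $-\frac1{12}\partial_\mu^2P=\cX_{\rm Lan}(T,\mu)$. By continuity, \eqref{X0} equals $\cX_{\rm Lan}$ at $\lambda=0$ for $T=0$ as well. By $iii)$,
\[
\cX_2(T,\mu,0)=\cX_{\rm Lan}(T,\mu)+O(\lambda^2).
\]
Now let $|b|\le\lambda^{2+\kappa}$. Proposition \ref{short} applies for $1\le|t|\le\lambda^{-2-2\eps}$, and Corollary \ref{long} applies for all larger $|t|$. Hence $|\partial_b^3P|\le C$ in this range of fields, and $\cX_2(T,\mu,b)=\cX_2(T,\mu,0)+O(\lambda^{2+\kappa})$. The estimate for $\cX_1$ follows by integration, since $P$ is even in $b$. \qed

\subsection{Proof of Theorem \ref{T2}}
Let $\kappa\le c_1$ be small. Set $t_-=\lambda^{-2+2\kappa}$, $t_+=\lambda^{-2-\kappa}$, and
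\[
\tilde a(t)=a_T(t)\big(\zeta(t/t_+)-\zeta(t/t_-)\big),\qquad\mathfrak g(x)=\frac1{2\pi}\int\tilde a(t)e^{itx}\,\dd t .
\]
The function $\tilde a$ is real and even, and it is supported in $t_-\le|t|\le2t_+$. Uniformly in $T$, $|\tilde a|\le Ct^{-2}$ and $|\tilde a'|\le C|t|^{-3}$. By \eqref{Psplit}, $P=P_1+P_2+P_3$, where
\begin{align*}
P_1&=P_{\rm reg}+\frac1{2\pi}\int(a_T-\tilde a)(t)\,e^{it\mu}\cK(t)\,\dd t,\\
P_2&=\int\mathfrak g(\mu-E)\,\Theta(E)(\rho-\rho_{\rm osc})(E)\,\dd E,\qquad P_3=\int\mathfrak g(\mu-E)\,\Theta(E)\rho_{\rm osc}(E)\,\dd E .
\end{align*}
We must compute $\partial_b^nP$ for $n=1,2$, up to an error $O(b^{5/2-2n}\lambda^\kappa)$. In the range of the theorem, $b^{5/2-2n}\ge\lambda^{5-4n+2\kappa}$.

\emph{The term $P_1$.} We use Proposition \ref{short} for $|t|\le2t_-$ and Corollary \ref{long} for $|t|\ge t_+$, both with $\eps=\kappa/4$. They give $|\partial_b^2P_1|\le C$ on the whole interval $|b|\le\lambda^{2-\kappa}$. Since $P_1$ is even in $b$, also $|\partial_bP_1|\le C|b|$. Both bounds are within the permitted error.

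\emph{The term $P_2$.} Write $\mathfrak g=\mathfrak g_4^{(4)}$, where $\hat{\mathfrak g}_4=t^{-4}\tilde a$. Then
\[
\|\mathfrak g_4\|_1\le C\|\hat{\mathfrak g}_4\|_2^{1/2}\|\hat{\mathfrak g}_4'\|_2^{1/2}\le Ct_-^{-6}.
\]
The difference $\rho-\rho_{\rm osc}$ is bounded in $L^1(J)$. By Proposition \ref{osc}, its $C^4(J)$ norm is therefore $O(\lambda^{-7+c_1})$. Four integrations by parts give $|P_2|\le C\lambda^{5+c_1-12\kappa}$. By \eqref{Kder} and \eqref{rosc}, for every $N$,
\[
|\partial_b^NP_2|\le C\big(t_+^{2N+4}+\lambda^{-1}(\lambda^2b)^{-N}\big)\le C\lambda^{-(4+2\kappa)N-12}.
\]
We apply \eqref{interp} on the interval $[\lambda^{2+\kappa},\lambda^{2-\kappa}]$, whose length exceeds $\lambda^2$. This gives
\[
|\partial_b^nP_2|\le C\lambda^{5-4n+c_1-C\kappa-C/N},\qquad n=1,2 .
\]
This is within the permitted error if $\kappa$ is small and $N$ is large.

\emph{The term $P_3$.} Since $\partial_bt_k=-t_k/b$, we have $\partial_b^n\rho_{\rm osc}=\pi^{-1}\Re\sum_ke^{it_kE}A_k(E)$, where
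\begin{gather*}
A_k(E)=(-1)^k(2\pi it_k)^{-1/2}\Big(\frac{-it_kE}b\Big)^ne^{it_k\lambda^2\sigma(E)}\big(1+O(b+\lambda^2)\big),\\
\|A_k\|_{C^3(J)}\le Ct_k^{n-1/2}b^{-n}e^{-c\lambda^2t_k}.
\end{gather*}
The sum of these norms over $k$ is at most $C\lambda^{1-4n-C\kappa}$. Since $|\tilde a'|\le Ct_-^{-3}$,
\begin{align*}
\int\mathfrak g(\mu-E)e^{it_kE}(\Theta A_k)(E)\,\dd E&=\frac1{2\pi}\int\tilde a(t)e^{it\mu}\,\widehat{\Theta A_k}(t-t_k)\,\dd t\\
&=\tilde a(t_k)e^{it_k\mu}A_k(\mu)+O\big(t_-^{-3}\|A_k\|_{C^3(J)}\big).
\end{align*}
Every $t_k$ exceeds $2t_-$. So $\tilde a(t_k)=-t_k^{-2}\cR_T(t_k)$ unless $t_k>t_+$, and the terms with $t_k>t_+$ sum to $O(\lambda^\infty)$. Therefore
\[
\partial_b^nP_3=-\frac1\pi\Re\sum_{k\ge1}\frac{(-1)^k\cR_T(t_k)}{(2\pi it_k)^{1/2}\,t_k^2}\Big(\frac{-it_k\mu}b\Big)^ne^{it_k(\mu+\lambda^2\sigma(\mu))}+O(\lambda^{7-4n-C\kappa}).
\]
Finally, $e^{it_k(\mu+\lambda^2\sigma(\mu))}=e^{-\pi k/(b\tau)}e^{2\pi ik\mu_*/b}$. The cases $n=1$ and $n=2$ are the two formulas of the theorem. \qed

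\section{Appendix}

\subsection{Proof of Lemma \ref{local}}
Let $\mathsf H_0$ be the kinetic part of $\mathsf H$. Let $\chi$ be a real cutoff on the scale $R$, supported in $\Lambda_{2R}$. For $\psi=G\varphi$ we have $\mathsf H_0\psi=\varphi+(z-U)\psi$ and
\[
\la\chi\psi,\mathsf H_0\chi\psi\ra=\Re\la\chi^2\psi,\mathsf H_0\psi\ra+O(\|\psi\|^2).
\]
Since $\|G\|\le1/\eta$, this gives $\|\mathsf H_0^{1/2}\chi G\|\le C\nu/\eta$. Applying this bound with a slightly larger cutoff, we get
\[
\|[\mathsf H,\chi]G\|\le C\nu/(R\eta),\qquad\|(1+\mathsf H_0)\chi G\|\le C\nu/\eta .
\]
The same estimates hold for $G^*$, $G'$ and $G'^*$. The diamagnetic inequality gives $\|g(1+\mathsf H_0)^{-1}\|_{\fI_2}\le C\|g\|_2$. This proves the first bound of the lemma.

Choose cutoffs $\chi_1,\dots,\chi_N$ such that $\chi_1=1$ on $\Lambda_R$ and $\chi_{k+1}=1$ near the support of $\chi_k$. Then $\chi_kGg=G'g+G'[\mathsf H,\chi_k]Gg$, and the same identity holds with $G$ in place of $G'$. Since $[\mathsf H,\chi_{k+1}]\chi_k=0$, iteration gives
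\[
(G-G')g=\pm(G'-G)[\mathsf H,\chi_N]\,G[\mathsf H,\chi_{N-1}]\cdots G[\mathsf H,\chi_1]\,Gg .
\]
The second bound follows. The bounds with $g$ on the left follow from the same argument for the adjoints. \qed

\subsection{Proof of Lemma \ref{conc}}

\emph{Kernels.} Let $b\ne0$ and $\mathcal L_n(s)=L_n(s)e^{-s/2}$, where $L_n$ is the Laguerre polynomial. Recall that $|\mathcal L_n|\le1$ on $[0,\infty)$. The formula for the Landau projections gives $F=\int\mathsf k_b(y)\mathsf T_y\,\dd y$. Here $\mathsf T_y$ is the translation by $y$ followed by multiplication by the magnetic phase, and
\[
\mathsf k_b(y)=\frac{|b|}{4\pi^2}\sum_{n\ge0}\mathcal L_n\big(\tfrac12|b|r^2\big)\int e^{iq_3y_3}F(E_n,q_3)\,\dd q_3,\qquad r^2=y_1^2+y_2^2 .
\]
In particular the kernel of $F$ is bounded by $\cT|F|$. For $b=0$, $\mathsf k_0$ is the inverse Fourier transform of $F(q)$. It is given by the same formula, with an integral over $E'>0$ in place of the Riemann sum and with $J_0(\sqrt{2E'}r)$ in place of $\mathcal L_n$. We claim that, for Schwartz $F$ and a suitable seminorm,
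\begin{equation}\label{ker}
|\mathsf k_b(y)|\le C|F|_*\la y\ra^{-12},\qquad|\mathsf k_b(y)-\mathsf k_0(y)|\le C|b|\,|F|_*\la y\ra^4 .
\end{equation}

Extend $F$ to a Schwartz function on $\R^2$. We have $s\mathcal L_n=(2n+1)\mathcal L_n-(n+1)\mathcal L_{n+1}-n\mathcal L_{n-1}$. So multiplying $\mathsf k_b$ by $r^2/2$ amounts to replacing $F$, in its first variable, by
\[
-E'\,\frac{F(E'+b)-2F(E')+F(E'-b)}{b^2}-\frac{F(E'+b)-F(E'-b)}{2b}.
\]
This operation is continuous on the Schwartz space, uniformly in $|b|\le1$. Multiplication by $y_3$ corresponds to $i\partial_{q_3}$. This proves the first bound in \eqref{ker}.

For the second bound, let $\omega(r)=\mathcal L_n(\frac12|b|r^2)-J_0(\sqrt{2E_n}r)$. Then $\omega(0)=\omega'(0)=0$ and
\[
\omega''+\omega'/r+2E_n\omega=\tfrac14b^2r^2\mathcal L_n .
\]
So the derivative of $(\omega'^2+2E_n\omega^2)^{1/2}$ is at most $b^2r^2/4$, and $|\omega|\le b^2r^4/48$. After replacing $\mathcal L_n$ by $J_0$ we are left with a Riemann sum. Its error is $O(|b|\la y\ra^2|F|_*)$, because $|\partial_{E'}J_0(\sqrt{2E'}r)|\le r^2/2$. This proves \eqref{ker}. The geometric mean of the two bounds gives
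\begin{equation}\label{ker1}
\|\mathsf k_b-\mathsf k_0\|_1\le C|b|^{1/2}|F|_* .
\end{equation}
After enlarging the seminorm, \eqref{ker} and \eqref{ker1} also hold for the kernels $\mathsf k^\sharp_b$ of $F_\theta^\sharp$.

\emph{Proof of $i)$.} We allow a bounded weight $g$ supported in $\Lambda$ in place of $\one_\Lambda$. Expanding $\xi$ in an orthonormal basis gives $AgV_\theta B=\sum_i\gamma_iX_i$, with independent standard Gaussian variables $\gamma_i$. The noncommutative Khintchine inequality \cite{LP,Pi} states that, for $2\le q<\infty$,
\[
\Big(\E\Big\|\sum_i\gamma_iX_i\Big\|_{\fI_q}^q\Big)^{1/q}\le C_q\Big(\Big\|\sum_iX_iX_i^*\Big\|_{\fI_{q/2}}^{1/2}+\Big\|\sum_iX_i^*X_i\Big\|_{\fI_{q/2}}^{1/2}\Big).
\]
We have $\sum X_iX_i^*=AgZ\bar gA^*$, where $Z$ has the kernel $(u_\theta*\bar u_\theta)(x-x')\,BB^*(x,x')$. Since $|BB^*(x,x')|\le[B]^2$, Schur's test gives $\|Z\|\le C[B]^2$. Also $\|Ag\|_{\fI_2}=[A]\,\|g\|_2$ and $[A]\le C\|A\|$. Hence $\|Ag\|_{\fI_q}\le C\|A\|\,\|g\|_\infty|\Lambda|^{1/q}$. The second sum is treated in the same way. Taking $q$ large, we get
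\begin{equation}\label{nck}
\|AgV_\theta B\|\prec\|g\|_\infty\big(\|A\|\,[B]+[A]\,\|B\|\big).
\end{equation}
The proof applies without change when $B$ is replaced by $\mathsf T_yB\mathsf T_y^*$.

\emph{Proof of $ii)$.} Let $\mathcal C_\theta=u_\theta*u_\theta$, so that $\E V_\theta(x)V_\theta(x-y)=\mathcal C_\theta(y)$ and $\mathsf k_0^\sharp=\mathcal C_\theta\mathsf k_0$. By \eqref{ker1}, up to an error of norm at most $C|b|^{1/2}|F|_*\le C\lambda^{1/2}|F|_*$,
\[
Y_{F,\theta}=\int\mathsf k_b(y)\,g_yZ_y\mathsf T_y\,\dd y,\qquad g_y=\one_{\Lambda\cap(\Lambda+y)},\quad Z_y=V_\theta V_\theta(\cdot-y)-\mathcal C_\theta(y).
\]
Since $\|g_yZ_y\|_\infty\prec1$, we get $\|Y_{F,\theta}\|\prec|F|_*$. For the last bound it suffices to show that $\|\Pi g_yZ_y\mathsf T_y\Pi\mathsf T_y^*\|\prec\lambda^{1/2}$, uniformly in $y$.

Let $\xi'$ be an independent copy of $\xi$. By Jensen's inequality we may replace $Z_y(\xi)$ by
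\[
Z_y(\xi)-Z_y(\xi')=V_\theta^+V_\theta^-(\cdot-y)+V_\theta^-V_\theta^+(\cdot-y),
\]
where $V_\theta^\pm=u_\theta*(\xi\pm\xi')/\sqrt2$ are independent copies of $V_\theta$. In each of the two terms we condition on the translated field and include it in the weight. Then \eqref{nck} gives the bound $[\Pi]$, and $[\Pi]\le C\lambda^{1/2}$ by \eqref{vol}. \qed

\begin{thebibliography}{99}

\bibitem{AC} J. Aguilar, J.-M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. \textbf{22} (1971), 269--279.

\bibitem{ABN} N. Angelescu, M. Bundaru, G. Nenciu, \emph{On the Landau diamagnetism}, Comm. Math. Phys. \textbf{42} (1975), 9--28.

\bibitem{BFSS} V. Bach, J. Fr\"ohlich, I. M. Sigal, A. Soffer, \emph{Positive commutators and the spectrum of Pauli--Fierz Hamiltonian of atoms and molecules}, Comm. Math. Phys. \textbf{207} (1999), 557--587.

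\bibitem{BH} S. Becker, R. Han, \emph{Density of states and delocalization for discrete magnetic random Schr\"odinger operators}, arXiv:2004.06189.

\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.

\bibitem{Bo} V. I. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, 1998.

\bibitem{BCS} P. Briet, H. D. Cornean, B. Savoie, \emph{A rigorous proof of the Landau--Peierls formula and much more}, Ann. Henri Poincar\'e \textbf{13} (2012), 1--40.

\bibitem{BS} P. Briet, B. Savoie, \emph{A rigorous approach to the magnetic response in disordered systems}, Rev. Math. Phys. \textbf{24} (2012), 1250022.

\bibitem{BLM} K. Broderix, H. Leschke, P. M\"uller, \emph{Continuous integral kernels for unbounded Schr\"odinger semigroups and their spectral projections}, J. Funct. Anal. \textbf{212} (2004), 287--323.

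\bibitem{CFS} F. Constantinescu, J. Fr\"ohlich, T. Spencer, \emph{Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice}, J. Stat. Phys. \textbf{34} (1984), 571--596.

\bibitem{Di} R. B. Dingle, \emph{Some magnetic properties of metals II. The influence of collisions on the magnetic behaviour of large systems}, Proc. Roy. Soc. London A \textbf{211} (1952), 517--525.

\bibitem{DS} M. Duerinckx, C. Shirley, \emph{A new spectral analysis of stationary random Schr\"odinger operators}, arXiv:2004.12025.

\bibitem{ESY} L. Erd\H{o}s, M. Salmhofer, H.-T. Yau, \emph{Quantum diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math. \textbf{200} (2008), 211--277.

\bibitem{HS} B. Helffer, J. Sj\"ostrand, \emph{On diamagnetism and de Haas--van Alphen effect}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{52} (1990), 303--375.

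\bibitem{HLMW} T. Hupfer, H. Leschke, P. M\"uller, S. Warzel, \emph{Existence and uniqueness of the integrated density of states for Schr\"odinger operators with magnetic fields and unbounded random potentials}, Rev. Math. Phys. \textbf{13} (2001), 1547--1581.

\bibitem{La} L. Landau, \emph{Diamagnetismus der Metalle}, Z. Phys. \textbf{64} (1930), 629--637.

\bibitem{LK} I. M. Lifshitz, A. M. Kosevich, \emph{Theory of magnetic susceptibility in metals at low temperatures}, Sov. Phys. JETP \textbf{2} (1956), 636--645.

\bibitem{LP} F. Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I \textbf{303} (1986), 289--292.

\bibitem{Pe} R. Peierls, \emph{Zur Theorie des Diamagnetismus von Leitungselektronen}, Z. Phys. \textbf{80} (1933), 763--791.

\bibitem{Pi} G. Pisier, \emph{Introduction to Operator Space Theory}, Cambridge University Press, 2003, Section 9.8.

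\bibitem{ST} H. Schulz-Baldes, S. Teufel, \emph{Orbital polarization and magnetization for independent particles in disordered media}, Comm. Math. Phys. \textbf{319} (2013), 649--681.

\bibitem{Sh} D. Shoenberg, \emph{Magnetic Oscillations in Metals}, Cambridge University Press, 1984.

\end{thebibliography}

\end{document}
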